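\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{UHypothesis}[Theorem]{Universal Hypothesis}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Notation}[Theorem]{Notation}
\newtheorem{Discussion}[Theorem]{Discussion}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ev}{\operatorname{ev}}

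\begin{document}

\title{A Bertini theorem for ordinary curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the corank of the Hasse--Witt matrix of a general curve of large degree on an arbitrary smooth projective surface $X$ of characteristic $p>0$: every exact regular differential on such a curve extends to $X$. This settles, for smooth surfaces, the problem of generic invertibility of Hasse--Witt matrices of hypersurface sections. It also shows that general complete intersection curves of large degree in a smooth projective variety $X$ of any dimension are ordinary if and only if Frobenius is bijective on $H^1(X,\OO_X)$. The proof smooths a pair of tangent curves, and controls the smoothing by one coefficient of the $(p-1)$st power of a local equation.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth connected projective variety over an algebraically closed field $k$ of characteristic $p>0$. Let $B_X=d\OO_X\subseteq\Omega^1_X$ be the sheaf of locally exact differentials, and set
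\[ S(X)=H^0(X,B_X), \qquad a(X)=\dim_k S(X). \]
The exact sequence $0\to\OO_X\to F_*\OO_X\to F_*B_X\to 0$ identifies $S(X)$ with the kernel of Frobenius on $H^1(X,\OO_X)$. If $X$ is a curve, then $a(X)$ is the corank of its Hasse--Witt matrix, and $X$ is \emph{ordinary} when $a(X)=0$.

Suppose that $X$ is a surface and that $L$ is an ample line bundle on it. For large $n$ we have $H^1(X,L^{-n})=0$, so $H^1(X,\OO_X)$ injects into $H^1(Y,\OO_Y)$ for every smooth $Y\in|L^n|$. Hence restriction $S(X)\to S(Y)$ is injective, and
\begin{equation}\label{intro: e} a(X)\leq a(Y). \end{equation}
Special curves need not give equality. For instance $a(\PP^2)=0$, while the Fermat curves of degree $p^e+1$ are supersingular. The problem is whether a \emph{general} curve of large degree gives equality. In particular, is a general curve of large degree on an ordinary surface ordinary?

Questions of this kind date from the work of Miller \cite{Mil} and Koblitz \cite{Kob}. Koblitz proved that general complete intersections in projective space have invertible Hasse--Witt matrix. He also studied hypersurface sections of a fixed variety, for which generic invertibility of the variable part in large degree appears in \cite{Kob} as the \emph{invertibility conjecture}, and he proved an asymptotic form of it. Illusie \cite{Ill} showed that general complete intersections in projective space are ordinary in the sense of Bloch and Kato \cite{BK}. Later results treat toric hypersurfaces \cite{Wan93,Wan04,Zhu} and abelian covers of the line \cite{Bla}. These exact results use monomial coordinates or an explicit ordinary degeneration, and an arbitrary surface offers neither. To our knowledge, the problem for an arbitrary surface was open even when $H^1(X,\OO_X)=0$.

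We solve it for every smooth surface and every $p$. Our results are as follows.

\begin{enumerate}
\item For all $n\gg0$ and general $Y\in|L^n|$, restriction $S(X)\to S(Y)$ is an isomorphism, so equality holds in \eqref{intro: e}. This is Theorem \ref{MainTheorem}.
\item For such $Y$, Frobenius is bijective on the variable part $H^1(Y,\OO_Y)/H^1(X,\OO_X)$ if and only if cup product with $n\,c_1(L)$ is injective on $S(X)$; see Theorem \ref{Invertibility: T}. Thus generic invertibility holds in all large degrees when $a(X)=0$, and fails in all large degrees divisible by $p$ when $a(X)>0$.
\item In any dimension $d\geq2$, a general complete intersection curve in $X$ with all degrees large is ordinary if and only if Frobenius is bijective on $H^1(X,\OO_X)$; see Theorem \ref{HigherDim: T}. As a consequence, every ordinary abelian variety is a quotient of an ordinary Jacobian.
\end{enumerate}

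We do not treat hypersurface sections of dimension at least two, and we give no explicit bound on $n$.

\begin{Example}
If $H^1(X,\OO_X)=0$, then a general curve of large degree on $X$ is ordinary. This applies to every smooth surface in $\PP^3$ and every K3 surface, including the supersingular ones.
\end{Example}

\begin{Example}
Let $(X,L)$ be a principally polarized supersingular abelian surface. Cup product with $c_1(L)$ is an isomorphism $H^0(X,\Omega^1_X)\to H^1(X,\omega_X)$. For large $n$, a general $Y\in|L^n|$ has genus $n^2+1$ and $a(Y)=a(X)$. Its $p$-rank is $n^2-1$ if $p\nmid n$, and is smaller if $p\mid n$.
\end{Example}

The starting point of the proof is an idea from Hern\'andez's comparison of $F$-pure and log canonical thresholds \cite{Her}. A coefficient of $f^{p-1}$ is a sum over the lattice points of a polytope determined by the monomials of $f$. The multinomial coefficients in this sum are units, and the terms cannot cancel when there is a single lattice point, or when the coefficients of $f$ are independent. In \cite{Her} this is used to certify $F$-purity. We apply it to the monomial $x^{p-1}y^{p-2}$ in a deformation of a tacnode. The resulting coefficient couples the singular point to the global differentials of the curve.

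This shows that when $Y_1\cup Y_2$ is smoothed, each suitable point of tangency of $Y_1$ and $Y_2$ removes one exact differential (Proposition \ref{Smoothing: P}). The effect is analogous to the rank one terms in the classical degeneration formulas for period matrices \cite{Fay}. It follows that the general value of $a(Y)$ is eventually independent of the degree. Once it can drop no further, the value of an exact differential of $Y$ on a tangent vector must depend only on the vector, and not on $Y$. The differential then descends to the projectivized tangent bundle of $X$, and from there to $X$.

\section{Coefficients of $(p-1)$st powers}

\begin{Notation}
For a polynomial or power series $h$ in $x$ and $y$ over a ring, $[x^iy^j]\,h$ is the coefficient of $x^iy^j$ in $h$.
\end{Notation}

\begin{Definition}
Let $b$ and $c$ be indeterminates. We set $G=y^2-x^2y+bx+c$ and
\[ \Theta(b,c)=[x^{p-1}y^{p-2}]\,G^{p-1}\in\mathbb{F}_p[b,c]. \]
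\end{Definition}

The proof of the next lemma is the non-cancellation argument of \cite[Section 3]{Her}.

\begin{Lemma}\label{Theta: L}
The polynomial $\Theta$ is non-zero.
\end{Lemma}

\begin{proof}
Expanding $G^{p-1}$ gives
\[ \Theta=\sum(-1)^{k_2}\binom{p-1}{k_1,k_2,k_3,k_4}b^{k_3}c^{k_4}, \]
where the sum is over all $(k_1,k_2,k_3,k_4)\in\mathbb{N}^4$ with
\begin{equation}\label{polytope: e}
k_1+k_2+k_3+k_4=p-1,\qquad 2k_2+k_3=p-1,\qquad 2k_1+k_2=p-2.
\end{equation}
A solution is determined by $k_3$, so distinct solutions give distinct monomials in $b,c$. Each multinomial coefficient divides $(p-1)!$ and is therefore a unit. It remains to exhibit one solution of \eqref{polytope: e}. We take $(0,0,1,0)$ if $p=2$, and otherwise
\[ \left(\tfrac{p-3}{4},\tfrac{p-1}{2},0,\tfrac{p+1}{4}\right)\text{ if }p\equiv3\bmod4,\qquad
\left(\tfrac{p-1}{4},\tfrac{p-3}{2},2,\tfrac{p-5}{4}\right)\text{ if }p\equiv1\bmod4. \qedhere \]
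\end{proof}

\begin{Lemma}\label{Weights: L}
Give $x,y,t$ the weights $1,2,1$. Let $b,c,\lambda,\mu\in k$, and let $f,u\in k[[x,y,t]]$ satisfy
\begin{align*}
f&=y^2-x^2y+bt^3x+ct^4+(\text{terms of weight}\geq5),\\
u&=\lambda x^2+\mu y+(\text{terms of weight}\geq3).
\end{align*}
Then, in $k[[t]]$,
\[ [x^{p-1}y^{p-1}]\,f^{p-1}u\equiv\Theta(b,c)\,(2\lambda+\mu)\,t^{p+1}\bmod t^{p+2}. \]
\end{Lemma}

\begin{proof}
All terms of $f^{p-1}u$ have weight at least $4p-2$. The part of weight $4p-2$ is the homogenization of $G^{p-1}(\lambda x^2+\mu y)$ with respect to $t$. Since $x^{p-1}y^{p-1}$ has weight $3p-3$, it suffices to show that
\[ [x^{p-1}y^{p-1}]\,yG^{p-1}=\Theta,\qquad [x^{p-1}y^{p-1}]\,x^2G^{p-1}=2\Theta. \]
The first identity is the definition of $\Theta$. For the second, work over $\mathbb{Z}[b,c]$. From $\partial_y(G^p)=p\,(2y-x^2)G^{p-1}$ we get
\[ [x^{p-1}y^{p-1}]\,(2y-x^2)G^{p-1}=[x^{p-1}y^{p}]\,G^p. \]
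The right side vanishes modulo $p$, because $p\nmid p-1$.
\end{proof}

\section{Exact differentials}

\begin{UHypothesis}
The field $k$ is algebraically closed of characteristic $p>0$. Until Subsection \ref{HigherDim: SS}, $X$ is a smooth connected projective surface over $k$, and $L$ is an ample line bundle on $X$.
\end{UHypothesis}

\begin{Discussion}\label{Cartier: D}
We use the following standard properties of the Cartier operator; see \cite[Theorem 7.2]{Kat} and \cite[Section 1.3]{BrK}. On a smooth variety it acts on closed $1$-forms, commutes with pullback, and has as kernel the locally exact forms. On a smooth curve $Y$, the space $S(Y)$ consists of the regular differentials of the form $dh$ with $h\in k(Y)$. A formal differential $\sum c_ix^i\,dx$ is exact if and only if $c_i=0$ for all $i\equiv-1\bmod p$. In particular, exact differentials have no residues.
\end{Discussion}

\begin{Discussion}\label{Families: D}
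We also need the operator on singular curves in $X$, and in families. Let $F:X\to X'$ be the relative Frobenius over $k$, and let $F_*\omega_X\to\omega_{X'}$ be the Cartier operator on top forms. Let $R$ be a $k$-algebra, and let $Y\subseteq X_R$ be an effective Cartier divisor, flat over $R$. Its base change $Y'\subseteq X'_R$ along the Frobenius of $R$ pulls back to $pY$ on $X_R$. Extending the Cartier operator $R$-linearly and twisting by $Y'$, we get a map
\[ F_*\omega_{X_R/R}(Y)\subseteq F_*\omega_{X_R/R}(pY)\longrightarrow\omega_{X'_R/R}(Y'). \]
Since $\omega_{Y/R}=\omega_{X_R/R}(Y)/\omega_{X_R/R}$, this induces an $R$-linear map
\[ \CC_Y:H^0(Y,\omega_{Y/R})\longrightarrow H^0(Y',\omega_{Y'/R}). \]
The construction commutes with base change. We write $S(Y)=\ker\CC_Y$, and $a(Y)=\dim S(Y)$ when $R$ is a field.

On the smooth locus of $Y$, the Poincar\'e residue identifies this operator with the usual one. Hence, if $R=k$ and $Y$ is reduced, then $S(Y)$ consists of the sections of $\omega_Y$ whose restriction to each component is an exact rational differential.
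\end{Discussion}

\begin{Lemma}\label{LocalCondition: L}
Let $R=k[[t]]$ and $\alpha\in S(Y)$. Let $x,y$ be formal coordinates at a closed point of $X$, let $f\in k[[x,y,t]]$ be a local equation of $Y$, and represent $\alpha$ by $u\,dx\wedge dy/f$. Then $[x^{p-1}y^{p-1}]\,f^{p-1}u$ is divisible by $f(0,0,t)^p$ in $k[[t]]$.
\end{Lemma}

\begin{proof}
The completed local ring of $X'_R$ is $A=k[[x^p,y^p,t]]$, and $f^p\in A$ is an equation of $Y'$. The Cartier operator sends $h\,dx\wedge dy$ to a generator of the canonical sheaf multiplied by
\[ \Lambda(h)=\sum_{i,j\geq0}\left([x^{pi+p-1}y^{pj+p-1}]\,h\right)x^{pi}y^{pj}. \]
As $u/f=f^{p-1}u/f^p$, the condition $\CC_Y(\alpha)=0$ gives $\Lambda(f^{p-1}u)\in f^pA$. Now set $x=y=0$.
\end{proof}

\begin{Definition}
For $\ell\geq0$, we call an ample line bundle $M$ on $X$ \emph{$\ell$-separating} if $H^1(X,M^{-1})=0$ and the map $H^0(X,M)\to H^0(Z,M|_Z)$ is surjective for every finite subscheme $Z$ of length at most $\ell$.
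\end{Definition}

\begin{Discussion}\label{Generic: D}
Let $M$ be ample with $H^1(X,M^{-1})=0$ and $|M|\neq\emptyset$. Every $Y\in|M|$ has $h^0(\OO_Y)=1$. Thus every member is connected, and the spaces $H^0(Y,\omega_Y)$ form a vector bundle on $|M|$ whose formation commutes with base change. The maps $\CC_Y$ form a morphism of vector bundles. Hence $a(Y)$ takes its least value on a dense open set, over which the spaces $S(Y)$ form a subbundle. We denote this least value by $\delta(M)$. We have $\delta(M)\leq a(Y)$ for every member $Y$ of $|M|$ defined over any extension field of $k$.
\end{Discussion}

\begin{Lemma}\label{Kappa: L}
There exist $\kappa>0$ and $n_0\geq1$ such that $L^n$ is $(2\kappa n+3)$-separating for all $n\geq n_0$.
\end{Lemma}

\begin{proof}
The vanishing of $H^1(X,L^{-n})$ for large $n$ follows from Serre duality and Serre vanishing. Choose $r$ such that $L^s$ is very ample for all $s\geq r$, and write $n=mr+s$ with $r\leq s<2r$. A subscheme of projective space of length at most $m+1$ imposes independent conditions on forms of degree $m$, and hence on sections of $L^{mr}$. Multiplying by a section of $L^s$ that is non-zero at each point of the subscheme gives the same for $L^n$. So any $\kappa<1/(2r)$ works for large $n$.
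\end{proof}

\section{Tangent curves and their smoothings}

\subsection{On curves with assigned tangents}

Recall that a finite subscheme of $X$ is \emph{curvilinear} if it is locally contained in a smooth curve.

\begin{Lemma}\label{Bertini: L}
Let $Z$ be curvilinear of length $\ell$, and let $M$ be $(\ell+3)$-separating. Then a general member of $|M|$ containing $Z$ is smooth and irreducible.
\end{Lemma}

\begin{proof}
For $Q\notin Z$, being singular at $Q$ imposes three independent conditions on the members containing $Z$. As $\dim X=2$, a general member is smooth outside $Z$. For $Q\in Z$, the ideal $I_Z\cap\m_Q^2$ is strictly smaller than $I_Z$ and has colength at most $\ell+2$. So some member containing $Z$ is smooth at $Q$, and then a general one is. Finally, all members are connected.
\end{proof}

\begin{Notation}
Let $\TT\to X$ be the $\PP^1$-bundle of lines in the tangent spaces of $X$. Let $\OO_{\TT}(1)$ be the dual of the tautological bundle, so that $H^0(\TT,\OO_{\TT}(1))=H^0(X,\Omega^1_X)$. We regard a point of $\TT$ as a subscheme of $X$ of length two.

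Let $\tau=(\tau_1,\dots,\tau_J)\in\TT^J$ have distinct supports $P_1,\dots,P_J$, and choose vectors $v_i$ spanning the lines $\tau_i$. For a smooth curve $Y$ containing $\tau$, set
\[ E(Y)=\{(\beta(v_1),\dots,\beta(v_J)):\beta\in S(Y)\}\subseteq k^J. \]
Rescaling the $v_i$ changes all the spaces $E(Y)$ by the same automorphism of $k^J$.
\end{Notation}

\begin{Definition}
Smooth irreducible curves $Y_1,Y_2$ form a \emph{tangent pair of type $\tau$} if both contain $\tau$, they meet with multiplicity exactly two at each $P_i$, and they meet transversally elsewhere.
\end{Definition}

\begin{Lemma}\label{Incidence: L}
Let $M_1,M_2$ be $(2J+3)$-separating. Let $I_J$ be the variety of triples $(\tau,Y_1,Y_2)$, where $\tau\in\TT^J$ has distinct supports and $Y_j\in|M_j|$ contains $\tau$. Then $I_J$ is irreducible, and a general triple has the following properties for $j=1,2$.
\begin{enumerate}
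\item The curves $Y_1,Y_2$ form a tangent pair of type $\tau$.
\item We have $a(Y_j)=\delta(M_j)$.
\item The functionals $\beta\mapsto\beta(v_i)$ with $i\leq\min\{J,\delta(M_j)\}$ are linearly independent on $S(Y_j)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The variety $I_J$ is a bundle of products of projective spaces over an open subset of $\TT^J$, so it is irreducible. By Lemma \ref{Bertini: L}, $Y_1$ and $Y_2$ are smooth and irreducible for a general triple.

Fix $\tau$ and a smooth $Y_1$. On the curves $Y_2$ containing $\tau$, meeting $Y_1$ with multiplicity at least three at $P_i$ is one non-trivial condition. Being tangent to $Y_1$ at another given point of $Y_1$ is two independent conditions. Hence a general $Y_2$ satisfies (1), which is an open condition on $I_J$.

The open set of $I_J$ where $Y_j$ is smooth surjects onto the irreducible variety of smooth members of $|M_j|$ with $J$ distinct marked points. Conditions (2) and (3) hold on a dense open subset of the latter variety, because a non-zero differential does not vanish at a general point.
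\end{proof}

\subsection{On smoothing tacnodes}

\begin{Notation}\label{Coordinates: N}
Let $Y_1,Y_2$ be a tangent pair of type $\tau$, and let $Y_0=Y_1+Y_2$. At $P_i$ there are formal coordinates in which $Y_1$ is $y=0$ and $Y_2$ is $y=x^2e(x)$, with $e$ a unit. Replacing $y$ by $y/e(x)$, we may assume that $Y_0$ has the equation
\[ f_0=y(y-x^2). \]
We take $v_i=\partial/\partial x$. A section $\alpha$ of $\omega_{Y_0}$ is a pair $(\alpha^{(1)},\alpha^{(2)})$ of rational differentials on $Y_1$ and $Y_2$, with at most simple poles at the nodes. Suppose that $\alpha$ is represented at $P_i$ by $u\,dx\wedge dy/f_0$. With a fixed sign convention for the residue, it restricts to $u\,dx/\partial_yf_0$, that is,
\begin{equation}\label{branches: e}
\alpha^{(1)}=-\frac{u(x,0)}{x^2}\,dx,\qquad \alpha^{(2)}=\frac{u(x,x^2)}{x^2}\,dx.
\end{equation}
\end{Notation}

\begin{Lemma}\label{NoPoles: L}
Suppose that $E(Y_1)+E(Y_2)=k^J$, and let $\alpha\in S(Y_0)$. Then $\alpha^{(j)}\in S(Y_j)$ for $j=1,2$, and at each $P_i$ we have $u\in(x^2,y)$.
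\end{Lemma}

\begin{proof}
The differentials $\alpha^{(j)}$ are exact, so they have no residues. Hence they are regular at the nodes. By \eqref{branches: e}, the polar part of $\alpha^{(j)}$ at $P_i$ is $(-1)^jc_i\,x^{-2}dx$, where $c_i=u(P_i)$.

Fix $j$, write $\alpha^{(j)}=dh$ with $h\in k(Y_j)$, and let $\beta\in S(Y_j)$. Integrating term by term at $P_i$ gives
\[ h=(-1)^{j+1}c_i\,x^{-1}+h_0+w^p,\qquad h_0\in k[[x]],\quad w\in k((x)). \]
At every other point of $Y_j$, the function $h$ is the sum of a power series and a $p$th power. The differential $w^p\beta$ is exact, so it has no residue. The residue theorem for $h\beta$ therefore gives
\[ \sum_i c_i\,\beta(v_i)=0. \]
Thus $(c_1,\dots,c_J)$ annihilates both $E(Y_1)$ and $E(Y_2)$, and so it is zero. Hence both $\alpha^{(j)}$ are regular, and \eqref{branches: e} shows that $x^2$ divides $u(x,0)$.
\end{proof}

The pairing $\Res(h\beta)$ used above comes from the self-duality of the sheaf of exact differentials on a curve \cite{Ray}.

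\begin{Proposition}\label{Smoothing: P}
Let $Y_1,Y_2$ be a tangent pair of type $\tau\in\TT^J$, where $J\geq0$. Suppose that $M=\OO_X(Y_1+Y_2)$ is $2J$-separating and that $E(Y_1)+E(Y_2)=k^J$. Then
\[ \delta(M)\leq a(Y_1)+a(Y_2)-J. \]
\end{Proposition}

\begin{proof}
By Lemma \ref{Theta: L}, there are $b,c\in k$ with $\Theta(b,c)\neq0$. Let $s_0\in H^0(X,M)$ define $Y_0$, and trivialize $M$ formally at each $P_i$ so that $s_0=y(y-x^2)$. The ideal of $\tau_i$ is $(x^2,y)$. Since $M$ is $2J$-separating, there are $s_1,s_2\in H^0(X,M)$ such that, at every $P_i$,
\[ s_1\equiv bx\quad\text{and}\quad s_2\equiv c\mod(x^2,y). \]
Let $R=k[[t]]$, and let $Y\subseteq X_R$ be defined by $s_0+t^3s_1+t^4s_2$. Its local equation $f$ at $P_i$ has the form required in Lemma \ref{Weights: L}, and $f(0,0,t)=ct^4$.

The source and target of $\CC_Y$ are finite free $R$-modules, so $S(Y)$ is saturated in the source. It follows that reduction modulo $t$ embeds $S(Y)/tS(Y)$ in $S(Y_0)$. By Discussion \ref{Generic: D}, the rank of $S(Y)$ is at least $\delta(M)$. By Lemma \ref{NoPoles: L}, $S(Y_0)\subseteq S(Y_1)\oplus S(Y_2)$. The map
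\[ \ev:S(Y_1)\oplus S(Y_2)\to k^J,\qquad(\beta_1,\beta_2)\mapsto\big(\beta_2(v_i)-\beta_1(v_i)\big)_{1\leq i\leq J} \]
is surjective by hypothesis. It is therefore enough to show that $\ev$ kills the reduction of every $\alpha\in S(Y)$.

Modulo $t^3$, the family $Y$ is the constant family $Y_0\times\Spec R/(t^3)$. Hence
\[ \alpha\equiv\alpha_0+t\alpha_1+t^2\alpha_2\bmod t^3,\qquad\alpha_0,\alpha_1,\alpha_2\in H^0(Y_0,\omega_{Y_0}). \]
As $\CC_Y$ is $R$-linear and commutes with base change, all three of $\alpha_0,\alpha_1,\alpha_2$ lie in $S(Y_0)$.

Represent $\alpha$ at $P_i$ by $u\,dx\wedge dy/f$, where $u=\sum_m t^mu_m(x,y)$. For $m\leq2$, the series $u_m$ represents $\alpha_m$, so $u_m\in(x^2,y)$ by Lemma \ref{NoPoles: L}. Consequently
\[ u=\lambda x^2+\mu y+(\text{terms of weight}\geq3), \]
where $\lambda x^2+\mu y$ is the part of $u_0$ of weight two. By Lemma \ref{LocalCondition: L}, the coefficient $[x^{p-1}y^{p-1}]\,f^{p-1}u$ is divisible by $t^{4p}$, and hence by $t^{p+2}$. Lemma \ref{Weights: L} now gives $\Theta(b,c)(2\lambda+\mu)=0$, so $2\lambda+\mu=0$. On the other hand, \eqref{branches: e} gives
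\[ \alpha_0^{(2)}(v_i)-\alpha_0^{(1)}(v_i)=(\lambda+\mu)-(-\lambda)=2\lambda+\mu. \]
This holds at every $P_i$, and so $\ev(\alpha_0)=0$.
\end{proof}

\section{Proof of the Main Theorem}

\begin{Theorem}\label{MainTheorem}
Let $X$ be a smooth connected projective surface over $k$, and let $L$ be ample. For every sufficiently large $n$, a general $Y\in|L^n|$ is smooth, and restriction
\[ H^0(X,B_X)\longrightarrow H^0(Y,B_Y) \]
is an isomorphism.
\end{Theorem}

\begin{Notation}
We fix $\kappa$ and $n_0$ as in Lemma \ref{Kappa: L}, and write $\delta(n)=\delta(L^n)$ for $n\geq n_0$.
\end{Notation}

\begin{Lemma}\label{Constant: L}
The sequence $\delta(n)$ is eventually constant.
\end{Lemma}

\begin{proof}
Let $n_0\leq n\leq n'$, and let $J$ be an integer with
\[ 0\leq J\leq\kappa n\qquad\text{and}\qquad J\leq\max\{\delta(n),\delta(n')\}. \]
Apply Lemma \ref{Incidence: L} to $L^n$ and $L^{n'}$. For a general triple, one of $E(Y_1)$ and $E(Y_2)$ is all of $k^J$. Proposition \ref{Smoothing: P} gives
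\begin{equation}\label{recursion: e} \delta(n+n')\leq\delta(n)+\delta(n')-J. \end{equation}

The case $J=0$ shows that $\delta$ is subadditive. By Fekete's lemma, $\delta(n)/n$ tends to a finite limit $\rho\geq0$. Now take $n'=n$ and $J=\min\{\lfloor\kappa n\rfloor,\delta(n)\}$ in \eqref{recursion: e}, divide by $n$, and let $n\to\infty$. We obtain $2\rho\leq2\rho-\min\{\kappa,\rho\}$, and so $\rho=0$.

Choose $N\geq n_0$ such that $\delta(m)\leq\kappa m/2$ for all $m\geq N$. If $N\leq n\leq n'\leq2n$, then $J=\max\{\delta(n),\delta(n')\}$ is allowed in \eqref{recursion: e}. Hence $\delta(n+n')\leq\delta(n)$ in this range.

Let $T$ be the set of $n\geq N$ at which $\delta$ takes its least value on $[N,\infty)$. We have shown that if $n\in T$, then every integer in $[2n,3n]$ is in $T$. By induction, $T$ contains every integer in $[2^in,3^in]$ for all $i\geq0$. These intervals cover $[4n,\infty)$.
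\end{proof}

\begin{Proposition}\label{Descent: P}
Let $\delta$ be the eventual value of $\delta(n)$. Then $\delta\leq a(X)$.
\end{Proposition}

\begin{proof}
We may assume that $\delta>0$. Fix $n$ so large that $\delta(n)=\delta(2n)=\delta$ and that both $L^n$ and $L^{2n}$ are $(2\delta+p+7)$-separating. We construct $\delta$ independent elements of $S(X)$ in four steps.

\medskip
\noindent\emph{Step 1: the values of exact differentials do not depend on the curve.}
Apply Lemma \ref{Incidence: L} with $M_1=M_2=L^n$ and $J=\delta+1$. For a general triple, $E(Y_1)$ and $E(Y_2)$ are hyperplanes in $k^{\delta+1}$, and both project isomorphically to the first $\delta$ coordinates. If they were distinct, they would span $k^{\delta+1}$, and Proposition \ref{Smoothing: P} would give $\delta(2n)\leq\delta-1$. Hence
\begin{equation}\label{equalE: e} E(Y_1)=E(Y_2) \end{equation}
on a dense open subset of $I_{\delta+1}$.

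Fix the first $\delta$ tangent lines $\tau=(\tau_1,\dots,\tau_\delta)$ in general position, so that the fiber of $I_{\delta+1}$ over $\tau$ meets this open set. Fix vectors $v_1,\dots,v_\delta$ spanning them. We use the following notation.
\begin{itemize}
\item $\Sigma\subseteq|L^n|$ is the linear system of curves containing $\tau$, and $\Sigma^{\rm sm}$ is its open set of smooth members.
\item $\sY\to\Sigma^{\rm sm}$ is the universal curve, and $\gamma:\sY\to\TT$ sends $(Y,P)$ to $T_PY$. Thus $\gamma^*\OO_{\TT}(1)=\omega_{\sY/\Sigma^{\rm sm}}$.
\item $U\subseteq\Sigma^{\rm sm}$ is the dense open set on which $a(Y)=\delta$ and evaluation at $v_1,\dots,v_\delta$ is an isomorphism $S(Y)\to k^\delta$.
\item $\TT^\circ\subseteq\TT$ is the complement of the fibers over $P_1,\dots,P_\delta$.
\end{itemize}

For $Y\in U$, let $\alpha_1^Y,\dots,\alpha_\delta^Y$ be the basis of $S(Y)$ dual to $v_1,\dots,v_\delta$. By Discussion \ref{Generic: D}, these differentials define regular sections $\alpha_1,\dots,\alpha_\delta$ of $\gamma^*\OO_{\TT}(1)$ on $\sY_U$. Equation \eqref{equalE: e} says that
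\begin{equation}\label{independent: e} \alpha_i^{Y_1}(v)=\alpha_i^{Y_2}(v) \end{equation}
whenever $v$ spans a general $\sigma\in\TT^\circ$ and $Y_1,Y_2$ are general members of $\Sigma$ containing $\sigma$.

\medskip
\noindent\emph{Step 2: descent to $\TT$.}
Since $L^n$ is $(2\delta+2)$-separating,
\[ \sP=\{(\sigma,Y)\in\TT^\circ\times\Sigma:\sigma\subseteq Y\} \]
is the projectivization of a vector bundle on $\TT^\circ$. Its open subset lying over $\Sigma^{\rm sm}$ is isomorphic to $\gamma^{-1}(\TT^\circ)$, since the tangent line to a smooth curve is cut out by one linear equation. In particular, $\gamma$ is smooth over $\TT^\circ$.

By \eqref{independent: e}, $\alpha_i$ is constant along the general fiber of $\sP\to\TT^\circ$. This bundle is Zariski locally trivial, so restricting $\alpha_i$ to a general local section gives a rational section $\eta_i$ of $\OO_{\TT}(1)$ with $\alpha_i=\gamma^*\eta_i$. By faithful flatness, $\eta_i$ is regular on the open set
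\[ O=\gamma(\sY_U)\cap\TT^\circ. \]

\medskip
\noindent\emph{Step 3: the sections $\eta_i$ have no poles.}
As $\TT$ is smooth, it suffices to show that $O$ meets every prime divisor $\Gamma\subseteq\TT$. The complement of $\TT^\circ$ has codimension two, so we can choose $\sigma\in\Gamma\cap\TT^\circ$ and $\sigma'\in\TT^\circ\setminus\Gamma$ with distinct supports. By Lemma \ref{Bertini: L}, some smooth irreducible $Y_*\in\Sigma$ contains both.

The divisor $\gamma^{-1}(\Gamma)\subseteq\sY$ meets the fiber $Y_*$ at the support of $\sigma$, and does not contain that fiber. Let $D$ be a component of $\gamma^{-1}(\Gamma)$ through this point. Then $\dim D=\dim\Sigma$, and $D\to\Sigma^{\rm sm}$ has a non-empty finite fiber. So $D$ dominates $\Sigma^{\rm sm}$. The non-empty open subsets $D\cap\sY_U$ and $D\cap\gamma^{-1}(\TT^\circ)$ of $D$ must meet, and hence $O\cap\Gamma\neq\emptyset$.

Therefore $\eta_i\in H^0(\TT,\OO_{\TT}(1))=H^0(X,\Omega^1_X)$, and $\eta_i$ pulls back to $\alpha_i^Y$ on each $Y\in U$. In particular, the $\eta_i$ are linearly independent.

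\medskip
\noindent\emph{Step 4: the forms $\eta_i$ are locally exact.}
Write $\eta=\eta_i$. The condition $\CC_Y(\eta|_Y)=0$ is closed on $\Sigma^{\rm sm}$ and holds on $U$. So it holds for every $Y\in\Sigma^{\rm sm}$.

Let $P$ be a point other than $P_1,\dots,P_\delta$, and write $\eta=A\,dx+B\,dy$ in local coordinates at $P$. For $\varepsilon\in k$, Lemma \ref{Bertini: L} gives a smooth $Y\in\Sigma$ containing the curvilinear scheme with ideal $(y-\varepsilon x^{p-1},x^p)$. Formally at $P$, this curve is a graph $y=\varphi(x)$ with $\varphi\equiv\varepsilon x^{p-1}\bmod x^p$. Since $\eta|_Y$ is exact,
\[ [x^{p-1}]\,\big(A(x,\varphi)+B(x,\varphi)\varphi'\big)=0. \]
The left side depends only on $\varphi$ modulo $x^p$, because the derivative of $x^p$ is zero. It is thus a polynomial in $\varepsilon$, and it vanishes identically. Its linear coefficient is $\partial_yA(P)-\partial_xB(P)$. Hence $d\eta$ vanishes at $P$, and so $\eta$ is closed.

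The image of $\eta$ under the Cartier operator is a regular $1$-form whose pullback to every $Y\in\Sigma^{\rm sm}$ is zero. By Lemma \ref{Bertini: L}, every point of $\TT^\circ$ is tangent to such a curve. So this $1$-form is zero, and $\eta\in S(X)$ by Discussion \ref{Cartier: D}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainTheorem}]
Let $n$ be large and $Y\in|L^n|$ general. Then $Y$ is smooth, and $a(Y)=\delta(n)\leq a(X)$ by Lemma \ref{Constant: L} and Proposition \ref{Descent: P}. As explained before \eqref{intro: e}, the map $S(X)\to S(Y)$ is injective. It is therefore an isomorphism.
\end{proof}

\section{Generic invertibility and ordinarity}

\subsection{The variable part of the Hasse--Witt matrix}

Let $c_1(L)\in H^1(X,\Omega^1_X)$ denote the Hodge class of $L$.

\begin{Theorem}\label{Invertibility: T}
For all sufficiently large $n$ and general $Y\in|L^n|$, the following are equivalent.
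\begin{enumerate}
\item Frobenius is bijective on $H^1(Y,\OO_Y)/H^1(X,\OO_X)$.
\item The map $S(X)\to H^1(X,\omega_X)$ given by cup product with $n\,c_1(L)$ is injective.
\end{enumerate}
When they hold, the genus of $Y$ minus its $p$-rank equals the dimension of the subspace of $H^1(X,\OO_X)$ on which Frobenius is nilpotent.
\end{Theorem}

\begin{proof}
Let $\partial:H^0(Y,\omega_Y)\to H^1(X,\omega_X)$ be the connecting map of
\[ 0\to\omega_X\to\omega_X(Y)\to\omega_Y\to0. \]
It is Serre dual to restriction on $H^1(\OO)$. So the quotient in (1) is dual to $\ker\partial$, and Frobenius is adjoint to the Cartier operator. Thus (1) holds if and only if $\partial$ is injective on $S(Y)$.

By Theorem \ref{MainTheorem}, every element of $S(Y)$ is $\eta|_Y$ for a unique $\eta\in S(X)$. If $f_i$ are local equations of $Y$, then the forms $\eta\wedge d\log f_i$ are local lifts of $\pm\eta|_Y$ to $\omega_X(Y)$. Hence $\partial(\eta|_Y)$ is represented by the cocycle $\pm\eta\wedge d\log(f_i/f_j)$, whose class is $\pm\eta\cup n\,c_1(L)$. This proves the equivalence.

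The genus minus the $p$-rank is the dimension of the nilpotent part of $H^1(Y,\OO_Y)$. This dimension is additive in exact sequences, which gives the last assertion.
\end{proof}

\subsection{Curves in varieties of any dimension}\label{HigherDim: SS}

From now on, $X$ is a smooth connected projective variety of dimension $d\geq2$, and $L$ is ample. A \emph{complete intersection of type $(n_1,\dots,n_c)$} is a subscheme of codimension $c$ cut out by sections of $L^{n_1},\dots,L^{n_c}$.

Fix $m_0$ such that, for all $m\geq m_0$, the bundle $L^m$ is very ample and $H^i(X,L^{-m})=0$ for $i<d$. Let $Z$ be a complete intersection with all degrees at least $m_0$. The Koszul complex shows that
\begin{equation}\label{Koszul: e} H^i(X,\OO_X)\longrightarrow H^i(Z,\OO_Z) \end{equation}
is bijective for $i<\dim Z$ and injective for $i=\dim Z$.

\begin{Theorem}\label{HigherDim: T}
With this notation, the following hold.
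\begin{enumerate}
\item Fix $m_1,\dots,m_{d-2}\geq m_0$. For all sufficiently large $n$, a general complete intersection curve $Y$ of type $(m_1,\dots,m_{d-2},n)$ has $a(Y)=a(X)$.
\item Suppose that Frobenius is bijective on $H^1(X,\OO_X)$. Then there is an $N$ such that a general complete intersection curve of type $(n_1,\dots,n_{d-1})$ is ordinary whenever all $n_i\geq N$.
\item If Frobenius is not bijective on $H^1(X,\OO_X)$, then no smooth complete intersection curve with all degrees at least $m_0$ is ordinary.
\end{enumerate}
\end{Theorem}

\begin{proof}
By \eqref{Koszul: e}, every smooth complete intersection curve $Y$ with degrees at least $m_0$ has $a(Y)\geq a(X)$. This proves (3).

The complete intersection curves of a given type form a flat family over an irreducible base, and they have $h^0(\OO)=1$. So the dimension of the kernel of Frobenius on $H^1(\OO)$ is upper semicontinuous in this family. In (1) and (2), it therefore suffices to find one curve for which this dimension is $a(X)$.

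For (1), choose a smooth complete intersection surface $Z$ of type $(m_1,\dots,m_{d-2})$. It is connected and has $a(Z)=a(X)$, by \eqref{Koszul: e}. Now apply Theorem \ref{MainTheorem} to $Z$.

For (2), choose $N\geq m_0$ such that (1) holds for all $n\geq N$ and each of the finitely many tuples with $m_0\leq m_i<2m_0$. For $i\leq d-2$, write $n_i=\sum_jm_{ij}$ with $m_0\leq m_{ij}<2m_0$. Choose general divisors $H_{ij}\in|L^{m_{ij}}|$ and $H\in|L^{n_{d-1}}|$. Their sum has simple normal crossings, so
\[ Y_0=H\cap\bigcap_{i=1}^{d-2}\Big(\sum_jH_{ij}\Big) \]
is a nodal complete intersection curve of type $(n_1,\dots,n_{d-1})$. Its components are smooth, and they are ordinary by (1). The space $H^1(Y_0,\OO_{Y_0})$ is an extension of the sum of the spaces $H^1(\OO)$ of the components by the first cohomology of the dual graph with coefficients in $k$. Frobenius is bijective on both, and hence on $H^1(Y_0,\OO_{Y_0})$.
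\end{proof}

The hypothesis of (2) holds in particular when $X$ is ordinary in the sense of \cite{BK}.

\begin{Corollary}\label{Jacobian: C}
Every ordinary abelian variety over $k$ is a quotient of the Jacobian of a smooth ordinary curve.
\end{Corollary}

\begin{proof}
We may assume that the abelian variety $A$ has dimension at least two. Theorem \ref{HigherDim: T} gives a smooth ordinary complete intersection curve $Y\subseteq A$. By \eqref{Koszul: e}, the map $\operatorname{Pic}^0A\to\operatorname{Pic}^0Y$ is injective on tangent spaces, so it has finite kernel. The dual map $\operatorname{Jac}Y\to A$ is therefore surjective.
\end{proof}

\begin{Corollary}
If Frobenius is bijective on $H^1(X,\OO_X)$, then every finite set of closed points of $X$ lies on an irreducible curve whose normalization is ordinary.
\end{Corollary}

\begin{proof}
Blowing up the points does not change $H^1(\OO)$. Apply Theorem \ref{HigherDim: T} to an ample line bundle on the blowup. A general complete intersection curve meets every exceptional divisor and is contained in none. It thus maps birationally onto a curve through the given points.
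\end{proof}

\begin{Remark}
We used that $Y$ is a curve in an essential way in Lemma \ref{NoPoles: L}. There the obstructions to prescribing poles of exact differentials are again exact differentials, and so they can be evaluated at points. For a hypersurface of dimension $e\geq2$, the corresponding obstructions lie in the kernel of Frobenius on $H^e(Y,\OO_Y)$. A way to detect such classes at singular points would be the first step toward extending Theorem \ref{MainTheorem} to higher dimension.
\end{Remark}

\end{document}
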